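\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\scshape Norms of ideals in large arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Voronoi summation and Deligne's bound give the coefficients of an $L$-function of degree $d$ the level of distribution $2/(d+1)$ in arithmetic progressions to prime moduli. We exceed this level for the Dedekind zeta function, and for every Hecke $L$-function, of every number field of degree $d\ge4$. In particular it is exceeded by certain cusp forms on $\GL(d)$ for each $d\geq 4$. For large $d$ our level is asymptotic to $4/d$, and we obtain the same asymptotic level in the Bombieri--Vinogradov theorem for primes in a Chebotarev class.
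\end{abstract}

\section{Introduction}\label{sec:intro}

A basic application of Voronoi summation is to the distribution of the coefficients $\lambda(n)$, $n\le X$, of an $L$-function of degree $d$ among residue classes modulo a prime $q$. The error term is transformed into a sum of about $q^d/X$ coefficients weighted by hyper-Kloosterman sums. If $\lambda(n)\ll n^\eps$, then estimating each term by Deligne's bound gives equidistribution for $q\le X^{2/(d+1)-\eps}$. Kowalski, Lin, and Michel \cite[\S1.1]{KLM} call $2/(d+1)$ the \emph{standard level of distribution} and ask whether it can be enlarged. This requires cancellation in a dual sum of length $q^{(d-1)/2}$, which is shorter by a factor $q^{1/2}$ than the sums in the subconvexity problem.

The standard level has been exceeded for various Dirichlet convolutions. Examples are the ternary divisor function \cite{FI}, the convolution of $1$ with the coefficients of a cusp form on $\GL(2)$ \cite{KMS}, and the convolution of $1$ with those of a level one cusp form on $\GL(3)$ \cite{KLM}. These proofs depend on the factorization of the $L$-function, and so do not apply to cusp forms themselves.

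A similar obstacle appears on average over the modulus. Murty and Murty \cite{MM} proved a Bombieri--Vinogradov theorem for primes in a Chebotarev class with level $1/\max(2,d-2)$, where $d$ may be taken to be the index of an abelian subgroup meeting the class. For a class of self-dual cusp forms on $\GL(d)$, Jiang, L\"u, Thorner, and Wang \cite{JLTW} reached $1/\max(2,d/2)$.

In this paper we answer the question of \cite{KLM} affirmatively for all Hecke $L$-functions of all number fields of degree $d\ge 4$. No factorization of the $L$-function and no hypothesis on the Galois group is needed. We also obtain a level larger than $2/d$ for Chebotarev classes when $d\ge17$.

The main new estimate (Theorem~\ref{thm:short}(a)) concerns hyper-Kloosterman sums evaluated at a norm form. We cover a box of algebraic integers by short segments of lines. On each line the norm is a polynomial of degree $d$ in one variable, and we show that only about $q^{(d+1)/2}$ polynomials modulo $q$ can fail to give cancellation. The shifting argument comes from Burgess \cite{Burgess}. It was carried over to finite fields and number fields in \cite{DL,Hinz}, to Kloosterman sums in \cite{FI,KMS}, and to characters evaluated at forms in \cite{PX}. The complete sums are treated by Xu's method of moments \cite{Xu}, in the form given to it by Fouvry, Kowalski, Michel, and Sawin \cite{FKMS}.

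To state the results, let $K$ be a number field of degree $d$ and let $\psi$ be a unitary Hecke character of $K$, of any conductor and infinity type. Write
\[
L(s,\psi)=\sum_{n\ge1}\lambda(n)n^{-s},\qquad \lambda(n)=\sum_{\N\mathfrak a=n}\psi(\mathfrak a).
\]
When $\psi$ is trivial, $\lambda(n)$ is the number of ideals of norm $n$. Define
\[
\kappa_1(d)=\frac{d+1}{2}-\max_{m\ge2}\frac{m(d-3)-d}{4m\,(m(d+1)-1)},\qquad
\kappa_2(d)=\min_{r\ge1}\Bigl(\frac d4+r+\frac d{4r}\Bigr),
\]
where $m$ and $r$ are integers. For every $d\ge4$ we have
\[
\frac d2<\kappa_1(d)<\frac{d+1}2\qquad\text{and}\qquad \frac d4+\sqrt d\le\kappa_2(d)\le \frac d4+\sqrt d+1.
\]
For example, $\kappa_1(4)=\frac52-\frac1{312}$, $\kappa_1(5)=3-\frac1{116}$, and $\kappa_1(6)=\frac72-\frac1{72}$.

\begin{theorem}\label{thm:main}
Let $d\ge4$ and $0<\theta<1/\min(\kappa_1(d),\kappa_2(d))$. There is a $\delta=\delta(d,\theta)>0$ such that
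\[
\sum_{\substack{n\le X\\ n\equiv a\ (\mathrm{mod}\ q)}}\lambda(n)
=\frac1{q-1}\sum_{\substack{n\le X\\ (n,q)=1}}\lambda(n)+O_{K,\psi,\theta}\Bigl(\frac{X^{1-\delta}}{q}\Bigr)
\]
for all primes $q\le X^\theta$ outside a finite set depending only on $K$ and $\psi$, and all $a$ coprime to $q$. In particular, one may take $\theta>2/(d+1)$.
\end{theorem}

Next let $L/\Q$ be a Galois extension with group $G$, and let $C$ be a conjugacy class of $G$. Let $\vartheta_C(y;q,a)$ be the sum of $\log p$ over the unramified primes $p\le y$ with Frobenius class $C$ and $p\equiv a\pmod q$.

\begin{theorem}\label{thm:BV}
Let $d\ge4$, and suppose that the indicator function of $C$ is a complex linear combination of characters induced from one-dimensional characters of subgroups of index at most $d$. Then for $0<\theta<1/\kappa_2(d)$ and $A>0$,
\[
\sum_{\substack{q\le x^\theta\\ L\cap\Q(\zeta_q)=\Q}}\ \max_{y\le x}\ \max_{(a,q)=1}
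\Bigl|\vartheta_C(y;q,a)-\frac{|C|}{|G|}\,\frac{y}{\varphi(q)}\Bigr|\ \ll_{L,d,\theta,A}\ \frac{x}{(\log x)^A}.
\]
\end{theorem}

The hypothesis holds if $C$ meets an abelian subgroup of index $d$. Indeed, if $g$ lies in the intersection, then $1_C=\frac{|C|}{|G|}\sum_\psi\overline{\psi(g)}\operatorname{Ind}\psi$, where $\psi$ runs over the characters of that subgroup.

\begin{remark}
If $K/\Q$ is cyclic and the Galois conjugates of $\psi$ are distinct, then $L(s,\psi)$ is the standard $L$-function of a cuspidal representation of $\GL(d)$ over $\Q$, by automorphic induction \cite{AC}. Thus Theorem~\ref{thm:main} exceeds the standard level for cusp forms in every rank $d\ge4$. It does not treat general cusp forms, nor the cuspidal case $d=3$ singled out in \cite{KLM}. We find cancellation in dual sums longer than $q^{(d+1)/4+\eps}$, and the exponents $(d+1)/4$ and $(d-1)/2$ coincide when $d=3$.
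\end{remark}

\begin{remark}
The exponent $\kappa_2$ comes from a character sum bound of classical type (compare \cite{Hinz}), which we prove in the form we need. It improves on $(d+1)/2$ only for $d\ge13$. One could use subconvexity in its place. A bound of Weyl strength, where available (see \cite{BFW} for totally real fields), leads to the exponent $d/3+2$. This is smaller than ours for a bounded range of degrees, but it does not improve on $(d+1)/2$ when $d\le9$.
\end{remark}

\section{Sums over ideals as sums over lattice points}\label{sec:lattice}

In this section the degree $d$ is arbitrary. Let $\OO$ be the ring of integers of $K$, let $\mathfrak d$ be its different, and put $D=\N\mathfrak d$. For $x\in K_\R=K\otimes\R$, let $N(x)$ be its norm, with sign, and let $\|x\|$ be the largest absolute value of its conjugates. Put $B(H)=\{x\in\OO:\|x\|\le H\}$ and $e(x)=\exp(2\pi ix)$. For a smooth function $W$, let $\|W\|_j$ be the supremum of the absolute values of its derivatives of order at most $j$. Implied constants may depend on $K$, $\psi$, $\eps$, and the integers $j,m,r$.

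Let $f$ be a positive multiple of $D$. A \emph{weight of period $f$} is a pair $(h,W)$, where $h:\OO/f\OO\to\C$ satisfies $|h|\le1$ and $W$ is a smooth function on $K_\R$ supported in $\|u\|\le1$. For a function $\Phi$ on $\Z$ and $H\ge1$, define
\[
S(\Phi)=S(\Phi;h,W,H)=\sum_{x\in\OO}h(x)\,\Phi(N(x))\,W(x/H).
\]

\begin{lemma}\label{lem:ideals}
There are $C_0\ge1$, a multiple $f$ of $D$, and finitely many integers $c_i\mid f$, all depending only on $K$ and $\psi$, with the following property. Let $X\ge1$, put $H=C_0X^{1/d}$, and let $V$ be smooth and supported in $[\frac12,1]$. Then there are weights $(h_i,W_i)$ of period $f$, with $\|W_i\|_j\ll\|V\|_j$ and with $h_i(x)=0$ unless $c_i\mid N(x)$, such that for every $\Phi$
\[
\sum_{n}\lambda(n)\Phi(n)V(n/X)=\sum_i\sum_{x\in\OO}h_i(x)\,\Phi\bigl(N(x)/c_i\bigr)\,W_i(x/H).
\]
\end{lemma}

\begin{proof}
Let $\mathfrak f$ be the conductor of $\psi$. For nonzero $x\in\OO$ we have $\psi((x))=\psi_0(x)\psi_\infty(x)$. Here $\psi_0$ is a character of $(\OO/\mathfrak f)^\times$, extended by zero, and $\psi_\infty$ is a unitary character of $K_\R^\times$. Represent the ideal classes by integral ideals $\mathfrak c$ prime to $\mathfrak f$. The integral ideals in the class of $\mathfrak c^{-1}$ are the $x\mathfrak c^{-1}$, with $0\ne x\in\mathfrak c$ taken modulo units.

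By the unit theorem there is a smooth function $\rho$ on $K_\R^\times$, invariant under positive scalars and compactly supported modulo them, with $\sum_{\eta\in\OO^\times}\rho(\eta u)=1$. Let $i$ run over the pairs $(\mathfrak c,\pm)$, and take
\[
c_i=\pm\N\mathfrak c,\qquad h_i=\overline{\psi(\mathfrak c)}\,\psi_0\,1_{\mathfrak c},\qquad
W_i(u)=\psi_\infty(H)\psi_\infty(u)\rho(u)V\bigl(C_0^dN(u)/c_i\bigr).
\]
For large $C_0$, each $W_i$ is supported in a fixed compact subset of $K_\R^\times$ on which $\|u\|\le1$. Finally, take $f=D\,\N\mathfrak f\prod\N\mathfrak c$.
\end{proof}

We next derive the Voronoi formula in this language. Let $q>1$ be squarefree and prime to $f$, and let $\chi$ be a primitive character modulo $q$. The ring $\OO/q\OO$ is a product of finite fields. The character $\chi\circ N$ is nontrivial on each of them, because norms of finite fields are surjective. Hence for $\xi\in\OO$
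\[
\sum_{x\in\OO/q\OO}\chi(N(x))\,e\bigl(\Tr(x\xi)/q\bigr)=\bar\chi(N(\xi))\,g(\chi),\qquad |g(\chi)|=q^{d/2}.
\]
Give $\OO$ covolume $1$ and put $\widehat W(v)=\int W(u)e(-\Tr(uv))\,du$. Apply Poisson summation modulo $fq$, and write the elements of the dual lattice $\mathfrak d^{-1}$ as $\xi/D$. By the Chinese remainder theorem,
\begin{equation}\label{eq:poisson}
S(\chi)=\frac{H^d}{q^d}\,g(\chi)\chi(fD)^d\sum_{\xi\in\OO}h^*(\xi)\,\bar\chi(N(\xi))\,\widehat W\Bigl(\frac{H\xi}{fDq}\Bigr).
\end{equation}
Here $h^*(\xi)=f^{-d}\sum_{x\in\OO/f\OO}h(qx)e(\Tr(x\xi)/(fD))$ for $\xi\in D\mathfrak d^{-1}$, and $h^*(\xi)=0$ otherwise. Thus $h^*$ has period $fD$, is bounded by $1$, and does not depend on $\chi$. The term $\xi=0$ vanishes, and $\sum_{\xi\ne0}|\widehat W(\xi/R)|\ll\|W\|_{d+1}R^d$ for every $R>0$. Therefore
\begin{equation}\label{eq:PV}
S(\chi)\ll f^d\,\|W\|_{d+1}\,q^{d/2}.
\end{equation}

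Now let $q$ be prime. The hyper-Kloosterman sum is
\[
\Kl_d(u)=q^{-(d-1)/2}\sum_{\substack{x_1,\dots,x_d\in\F_q^\times\\ x_1\cdots x_d=u}}e\Bigl(\frac{x_1+\cdots+x_d}q\Bigr).
\]
Thus $\Kl_d(0)=0$, and $|\Kl_d|\le d$ by Deligne's bound. The Hasse--Davenport relation gives $g(\chi)=\pm\tau(\chi)^d$, where $\tau(\chi)$ is the usual Gauss sum and the sign is independent of $\chi$. For $b$ prime to $q$, put
\[
\Phi_b(n)=1_{n\equiv b\ (\mathrm{mod}\ q)}-\frac{1_{(n,q)=1}}{q-1}=\frac1{q-1}\sum_{\chi\ne1}\bar\chi(b)\chi(n).
\]
Averaging \eqref{eq:poisson} over $\chi$ gives, with $b'\equiv b(fD)^{-d}\pmod q$,
\begin{equation}\label{eq:voronoi}
S(\Phi_b)=\pm\frac{H^d}{q^{(d+1)/2}}\sum_{\substack{\xi\in\OO\\ q\nmid N(\xi)}}h^*(\xi)
\Bigl(\Kl_d(b'N(\xi))-\frac{(-1)^d}{(q-1)q^{(d-1)/2}}\Bigr)\widehat W\Bigl(\frac{H\xi}{fDq}\Bigr).
\end{equation}

To estimate this sum we use Deligne's theory of weights \cite{Deligne} and the two results below. Sheaves have coefficients in $\overline\Q_\ell$ for some $\ell\neq q$, and we identify this field with $\C$. For $\beta\in\overline\F_q$, let $\mathcal L_\beta$ be the character of the wild inertia group at $\infty\in\mathbb P^1$ given by the Artin--Schreier sheaf of the linear function $\beta x$. The map $\beta\mapsto\mathcal L_\beta$ is an injective homomorphism.

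\begin{theorem}[Deligne, Katz; see {\cite[4.1.1, 7.4.1, 10.4.5, 11.1]{Katz}}]\label{thm:katz}
Let $q>d\ge2$. There is a lisse sheaf $\mathcal K$ of rank $d$ on $\mathbb G_m/\F_q$, pure of weight $0$, with trace function $(-1)^{d-1}\Kl_d$. Its geometric monodromy group is $\mathrm{SL}_d$ for odd $d$ and $\mathrm{Sp}_d$ for even $d$. Its local monodromy at $0$ is unipotent with one Jordan block. After pullback by $x\mapsto x^d$, wild inertia at $\infty$ acts by $\bigoplus_{\zeta^d=1}\mathcal L_{d\zeta}$.
\end{theorem}

\begin{theorem}[Sawin, Forey, Fres\'an, Kowalski {\cite[\S\S6--7]{QST}}]\label{thm:qst}
Let $\mathcal E$ be a complex on $\mathbb A^n/\F_q$ obtained from the Artin--Schreier sheaf by a fixed sequence of pullbacks, tensor products, shifts, twists, and direct images with compact support, along fixed morphisms of quasi-projective schemes over $\Z$. Then $\mathbb A^n$ can be partitioned into smooth locally closed subvarieties over $\F_q$ on which the cohomology sheaves of $\mathcal E$ are lisse. The number of these subvarieties, their degrees, and the sum of the ranks of the cohomology sheaves are bounded independently of $q$.
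\end{theorem}

\section{Proofs}\label{sec:proof}

We first state the estimates for lattice point sums from which Theorems~\ref{thm:main} and~\ref{thm:BV} will follow.

\begin{theorem}\label{thm:short}
Let $(h,W)$ be a weight of period $f$, let $H\ge1$, and let $q>1$ be prime to $f$.
\begin{enumerate}
\item[\rm(a)] Suppose that $q>d\ge2$ is prime, $q\nmid b$, and $H\le q^{1/2}$. Let $m\ge2$ and $r=m(d+1)$. Then
\[
\sum_{x\in\OO}h(x)\Kl_d(bN(x))W(x/H)\ll q^\eps f^d\|W\|_{d+1}\,H^{d(1-1/r)}\,q^{\frac1{4r}\left(d+1+\frac dm\right)}.
\]
\item[\rm(b)] Suppose that $q$ is squarefree and $\chi$ is primitive modulo $q$. Then for all $d\geq1$ and $r\ge1$,
\[
\sum_{x\in\OO}h(x)\chi(N(x))W(x/H)\ll q^\eps f^d\|W\|_{d+1}\,H^{d(1-1/r)}\,q^{\frac{d(r+1)}{4r^2}}.
\]
\end{enumerate}
\end{theorem}

The proof rests on three lemmas. We also need a standard count. By the finiteness of the class group and the unit theorem, every nonzero integral ideal $\mathfrak e$ has a basis of elements with $\|x\|\ll(\N\mathfrak e)^{1/d}$. All its nonzero elements have $\|x\|\ge(\N\mathfrak e)^{1/d}$. Hence, uniformly for $Y\ge1$ and in $\mathfrak e$,
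\begin{equation}\label{eq:count}
\#\{0\ne y\in\mathfrak e\cap B(Y)\}=c_K\frac{Y^d}{\N\mathfrak e}+O(Y^{d-1}),\qquad
\#\{0\ne y\in\mathfrak e\cap B(Y)\}\ll\frac{Y^d}{\N\mathfrak e},
\end{equation}
with $c_K>0$.

\begin{lemma}\label{lem:shift}
Let $q>1$ be squarefree and prime to $f$, and let $\Phi:\Z/q\Z\to\C$ satisfy $|\Phi|\le d$. Let $T\ge1$ and let $\mathcal T\subset B(T)$ be nonempty. Suppose that $M\ge T^d$ satisfies
\begin{equation}\label{eq:moment}
\sum_{z\in\OO/q\OO}\ \max_{s\in(\Z/q\Z)^\times}\Bigl|\frac1{|\mathcal T|}\sum_{t\in\mathcal T}\gamma_t\,\Phi(sN(z+t))\Bigr|^{2r}\le M
\end{equation}
whenever $|\gamma_t|\le1$. If $H^2\le qT$, then
\[
S(\Phi)\ll q^\eps f^d\|W\|_{d+1}\,H^{d(1-1/r)}\,(T^dM)^{1/(2r)}.
\]
\end{lemma}

\begin{proof}
If $H<fT$, this follows from the trivial bound $S(\Phi)\ll\|W\|_0H^d$. Otherwise put $Y=H/(fT)\ge1$, so that $HY\le q$. Let $\mathcal Y$ be the set of $y\in B(Y)$ that are invertible modulo $q$. Then $|\mathcal Y|\gg q^{-\eps}Y^d$. This is clear for $Y^d\le q^\eps$, since $1\in\mathcal Y$. For larger $Y$ it follows from \eqref{eq:count} by inclusion-exclusion over the ideals dividing $q$.

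Replace $x$ by $x+fyt$ and average over $y\in\mathcal Y$ and $t\in\mathcal T$:
\[
S(\Phi)=\frac1{|\mathcal Y||\mathcal T|}\sum_{x\in B(2H)}h(x)\sum_{y\in\mathcal Y}\sum_{t\in\mathcal T}\Phi(N(x+fyt))\,W\Bigl(\frac{x+fyt}H\Bigr).
\]
Fix a smooth function $U$ that equals $1$ on $\|u\|\le1$ and is supported in $\|u\|\le2$. Since $\|fTy\|\le H$, the Fourier transform of $u\mapsto U(u)W((x+fTyu)/H)$ is $O(\|W\|_{d+1}(1+\|v\|)^{-d-1})$, uniformly in $x$ and $y$. Fourier inversion at $u=t/T$ therefore gives
\[
S(\Phi)\ll\frac{\|W\|_{d+1}}{|\mathcal Y|}\ \sup_{|\gamma_t|\le1}\ \sum_{x\in B(2H)}\sum_{y\in\mathcal Y}\Bigl|\frac1{|\mathcal T|}\sum_{t\in\mathcal T}\gamma_t\,\Phi(N(x+fyt))\Bigr|.
\]
Modulo $q$ we have $N(x+fyt)\equiv sN(z+t)$, where $z\equiv x(fy)^{-1}$ and $s=N(fy)$. Let $\nu(z)$ be the number of pairs $(x,y)$ giving rise to $z$. We claim that
\begin{equation}\label{eq:energy}
\sum_z\nu(z)\ll H^d|\mathcal Y|,\qquad \sum_z\nu(z)^2\ll q^\eps H^d|\mathcal Y|.
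\end{equation}
The first bound is clear. The second sum counts solutions of $x'y=xy'+qw$, where $w\in B(4)$ because $HY\le q$. If $x'=0$, then $q\mid x$, which leaves $O(|\mathcal Y|^2)$ solutions. For the other solutions fix $x$, $y'$, and $w$. The ideal $(y)$ divides a fixed nonzero element of norm $O(q^d)$, and it has $O((\log 2q)^d)$ generators in $B(Y)$. There are thus $O(q^\eps)$ choices of $(x',y)$, which proves \eqref{eq:energy}.

By H\"older's inequality and \eqref{eq:moment}, the sum over $x$ and $y$ is at most $(\sum\nu)^{1-1/r}(\sum\nu^2)^{1/(2r)}M^{1/(2r)}$. Hence
\[
S(\Phi)\ll q^\eps\|W\|_{d+1}H^d\Bigl(\frac M{H^d|\mathcal Y|}\Bigr)^{1/(2r)},
\]
and the lower bound for $|\mathcal Y|$ finishes the proof.
\end{proof}

In the next two lemmas $q>d\geq2$ is prime. Extend $\mathcal K$ by zero to $\mathbb A^1$. For a finite extension $\F$ of $\F_q$, let $\mathcal K_\F$ denote its trace function on $\F$. Let $\mathcal P=\mathbb G_m\times\mathbb A^d$ be the space of polynomials of degree exactly $d$ in one variable.

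\begin{lemma}\label{lem:products}
For all but $O(|\F|^{m(d+1)})$ tuples $(P_1,\dots,P_{2m})\in\mathcal P(\F)^{2m}$,
\[
\sum_{t\in\F}\ \prod_{j=1}^m\mathcal K_\F(P_j(t))\,\overline{\mathcal K_\F(P_{m+j}(t))}\ll|\F|^{1/2}.
\]
The implied constants may depend on $q$, but not on $\F$.
\end{lemma}

\begin{proof}
For $P\in\mathcal P(\overline\F_q)$, regard $P^*\mathcal K$ as a representation of the absolute Galois group $\Gamma$ of $\overline\F_q(t)$. The groups $\mathrm{SL}_d$ and $\mathrm{Sp}_d$ are connected, so $P^*\mathcal K$ has the same geometric monodromy group as $\mathcal K$. Call $P$ and $P'$ \emph{equivalent} if the same elements of $\Gamma$ act as scalars on $P^*\mathcal K$ and on $P'^*\mathcal K$.

We first show that an equivalence class has at most $d^dq^{d-1}$ elements. By Theorem~\ref{thm:katz}, inertia at a finite point $c$ acts by scalars exactly when $P(c)\ne0$. Equivalent polynomials therefore have the same zeros, which leaves at most $d^d$ possibilities up to a scalar multiple. Write the leading coefficient of $P$ as $\alpha^d$. Then $P(t)=x^d$ for some $x=\alpha t+O(1)$ in $\overline\F_q((1/t))$, so wild inertia at $\infty$ acts on $P^*\mathcal K$ by $\bigoplus_\zeta\mathcal L_{d\zeta\alpha}$. The subgroup acting by scalars is the common kernel of the $\mathcal L_{d(\zeta-1)\alpha}$, and has index at most $q^{d-1}$. Fix a $d$-th root of unity $\zeta\ne1$. If $P'$ is equivalent to $P$ and has leading coefficient $\alpha'^d$, then $\mathcal L_{d(\zeta-1)\alpha'}$ is trivial on this subgroup. This leaves at most $q^{d-1}$ values of $\alpha'$, as required.

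It follows that there are $O(|\F|^{m(d+1)})$ tuples in which every entry is equivalent to another entry. Consider any other tuple, and choose $i$ such that $P_i$ is equivalent to no $P_j$ with $j\ne i$. Let $\mathcal F_j$ be $P_j^*\mathcal K$ for $j\le m$ and its dual for $j>m$. We apply the Goursat--Kolchin--Ribet argument (compare \cite[\S1.8]{ESDE}).

Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the image of $\Gamma$ on $\bigoplus\mathcal F_j$. It is reductive, and it embeds in a product of simple Lie algebras while surjecting onto each factor. Hence it is semisimple. For each $j$, exactly one simple ideal $\mathfrak s_j$ of $\mathfrak g$ acts nontrivially on $\mathcal F_j$. This ideal acts irreducibly and is normalized by $\Gamma$. By Schur's lemma, an element of $\Gamma$ is scalar on $\mathcal F_j$ if and only if it centralizes $\mathfrak s_j$. Therefore $\mathfrak s_i\ne\mathfrak s_j$ for $j\ne i$.

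As a representation of $\mathfrak s_i$, the product $\bigotimes\mathcal F_j$ is thus a multiple of $\mathcal F_i$, and it has no geometric coinvariants. On the complement of the zeros of $P_1\cdots P_{2m}$ in $\mathbb A^1$, this sheaf is lisse and pure of weight $0$, and its $H^0_c$ and $H^2_c$ vanish. It is tame at the zeros and has slopes at most $1$ at $\infty$. The Euler--Poincar\'e formula then bounds $\dim H^1_c$ in terms of $d$ and $m$. The estimate follows from the trace formula and \cite{Deligne}.
\end{proof}

\begin{lemma}\label{lem:polynomials}
Let $r=m(d+1)$ and $T=\lfloor q^{1/(2m)}\rfloor$. If $|\gamma_t|\le1$, then
\[
\sum_{P\in\mathcal P(\F_q)}\Bigl|\frac1T\sum_{t=1}^T\gamma_t\Kl_d(P(t))\Bigr|^{2r}\ll_{d,m}q^{(d+1)/2}.
\]
\end{lemma}

\begin{proof}
We use the method of \cite{Xu} and \cite[\S2]{FKMS}. For $\mathbf t\in\F^{2r}$, put
\[
\Sigma_\F(\mathbf t)=\sum_{P\in\mathcal P(\F)}\ \prod_{i=1}^r\mathcal K_\F(P(t_i))\,\overline{\mathcal K_\F(P(t_{r+i}))}.
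\]
Interchanging summations and applying Lemma~\ref{lem:products}, we find
\begin{equation}\label{eq:xu}
\begin{split}
\sum_{\mathbf t\in\F^{2r}}|\Sigma_\F(\mathbf t)|^{2m}
&=\sum_{P_1,\dots,P_{2m}}\Bigl|\sum_{t\in\F}\prod_{j=1}^m\mathcal K_\F(P_j(t))\,\overline{\mathcal K_\F(P_{m+j}(t))}\Bigr|^{2r}\\
&\ll_q|\F|^{2m(d+1)+r}+|\F|^{m(d+1)+2r}\ll|\F|^{3r}.
\end{split}
\end{equation}
The dependence on $q$ is harmless, since we use \eqref{eq:xu} only as $[\F:\F_q]\to\infty$.

The functions $\Sigma_\F$ are the trace functions of a complex $\mathcal E$ on $\mathbb A^{2r}$. It is the direct image with compact support, from $\mathcal P\times\mathbb A^{2r}$, of a tensor product of pullbacks of $\mathcal K$; note that $\overline{\mathcal K_\F(u)}=\mathcal K_\F((-1)^du)$. The complex $\mathcal E$ is mixed with integral weights by \cite{Deligne}, and Theorem~\ref{thm:qst} applies to it.

Let $Z$ be a connected component of one of the resulting subvarieties, and suppose that $Z(\F_q)\ne\emptyset$. Then $Z$ is geometrically irreducible, of dimension $n$, say. In the Grothendieck group of lisse sheaves on $Z$, write $\mathcal E|_Z=\sum_j a_j\mathcal G_j$, with distinct irreducible $\mathcal G_j$ and nonzero integers $a_j$. If the sum is empty, then $\Sigma_\F$ vanishes on $Z$. Otherwise each $\mathcal G_j$ is pure. Let $w$ be the largest weight that occurs, and let $J$ index the constituents of weight $w$. Since the ranks are bounded,
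\begin{equation}\label{eq:pointwise}
\Sigma_{\F_q}(\mathbf t)\ll_{d,m}q^{w/2}\qquad(\mathbf t\in Z(\F_q)).
\end{equation}

We claim that $n+mw\le3r$. Let $E_{ij}$ be the space of geometric coinvariants of $\mathcal G_i\otimes\mathcal G_j^\vee$. As $l=[\F:\F_q]\to\infty$, the trace formula and \cite{Deligne} give
\[
|\F|^{-n-w}\sum_{\mathbf t\in Z(\F)}|\Sigma_\F(\mathbf t)|^2=\sum_{i,j\in J}a_ia_j\operatorname{tr}(\mathrm{Frob}_q^{\,l}\mid E_{ij})+o(1).
\]
The Frobenius eigenvalues on these $E_{ij}$ have absolute value $1$. Since $\mathcal G_i\otimes\mathcal G_j^\vee$ is semisimple, the eigenvalue $1$ occurs once if $i=j$ and does not occur otherwise. The Ces\`aro mean over $l$ of the right side therefore tends to $\sum_{j\in J}a_j^2\ge1$. Since $|Z(\F)|\sim|\F|^n$, H\"older's inequality gives $\sum_{Z(\F)}|\Sigma_\F|^{2m}\gg|\F|^{n+mw}$ for infinitely many $l$. The claim follows from \eqref{eq:xu}.

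A variety of dimension $n$ and bounded degree has $O(T^n)$ points with all coordinates in $\{1,\dots,T\}$, as one sees by slicing with coordinate hyperplanes. By \eqref{eq:pointwise} and the claim, the sum of $|\Sigma_{\F_q}|$ over these points of $Z$ is
\[
\ll T^nq^{(3r-n)/(2m)}\le q^{3r/(2m)}=q^{3(d+1)/2}.
\]
There are boundedly many $Z$. Expanding the $2r$-th power, we see that the sum in the lemma is at most
\[
T^{-2r}\sum_{\mathbf t\in\{1,\dots,T\}^{2r}}|\Sigma_{\F_q}(\mathbf t)|\ll q^{-(d+1)}q^{3(d+1)/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
(a) Take $T=\lfloor q^{1/(2m)}\rfloor$, $\mathcal T=\{1,\dots,T\}$, and $\Phi(n)=\Kl_d(bn)$. For $z\in\OO/q\OO$ and $s\in\F_q^\times$, the polynomial $P(t)=bsN(z+t)$ lies in $\mathcal P(\F_q)$. It determines $s$ and the characteristic polynomial of $z$. Since $\OO/q\OO$ is a product of at most $d$ fields, each $P$ arises from at most $d^d$ pairs $(z,s)$. Lemma~\ref{lem:polynomials} therefore gives \eqref{eq:moment} with $M\asymp q^{(d+1)/2}$, and Lemma~\ref{lem:shift} gives the result.

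(b) If $H>q^{1/2+1/(4r)}$, the bound follows from \eqref{eq:PV}. Otherwise take $T=q^{1/(2r)}$ and $\mathcal T=B(T)$, so that $H^2\le qT$. By Lemma~\ref{lem:shift}, it suffices to prove \eqref{eq:moment} with $M\ll q^{d/2+\eps}$. The variable $s$ plays no role because $\chi$ is multiplicative.

Expand the $2r$-th power. The $O(|\mathcal T|^r)$ tuples $(t_1,\dots,t_{2r})$ in which every entry is repeated contribute $O(q^d|\mathcal T|^{-r})=O(q^{d/2})$. In any other tuple, some entry $t_j$ differs from all the rest. The sum over $z$ factors over the prime ideals $\mathfrak q\mid q$. By Weil's bound \cite[Theorem 11.23]{IK}, the factor at $\mathfrak q$ is at most $2r(\N\mathfrak q)^{1/2}$ unless $\mathfrak q$ divides some $t_i-t_j$ with $i\ne j$. The sum over $z$ is thus
\[
\ll q^{d/2+\eps}\prod_{i\ne j}\N\bigl((t_i-t_j)\OO+q\OO\bigr).
\]
By \eqref{eq:count}, we have $\sum_{0\ne t\in B(2T)}\N(t\OO+q\OO)\ll q^\eps T^d$. Summing over the tuples and adjusting $\eps$ gives the required bound.
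\end{proof}

In the remaining proofs $\eps$ is small in terms of $d$ and $\theta$. For small $\Delta>0$, let $V_\Delta$ be a smooth function supported in $[\frac12,1]$ and equal to $1$ on $[\frac12+\Delta,1-\Delta]$, with $0\le V_\Delta\le1$ and $\|V_\Delta\|_j\ll\Delta^{-j}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $f$ as in Lemma~\ref{lem:ideals}, and assume that $q>d$ and $q\nmid f$. We must bound $\sum_{n\le X}\lambda(n)\Phi_a(n)$. Put $\Delta=X^{-\eps}$. Divide $[1,X]$ into intervals $(X'/2,X']$, discard those with $X'<\Delta X$, and replace the indicator function of each remaining interval by $V_\Delta(n/X')$. Since $\lambda(n)\ll n^{\eps/4}$ and $q\le X^{1/2}$, the error is $O(X^{1-\eps/2}/q)$.

By Lemma~\ref{lem:ideals}, it remains to bound $O(\log X)$ sums $S(\Phi_b;h,W,H)$, in which $b=ac_i$, $\|W\|_j\ll\Delta^{-j}$, and $\Delta X\le H^d\ll X$.

Suppose first that $\theta<1/\kappa_2(d)$, and let $r$ attain the minimum defining $\kappa_2(d)$. Applying Theorem~\ref{thm:short}(b) to each nontrivial character modulo $q$ gives
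\[
S(\Phi_b)\ll X^{1-1/r+O(\eps)}q^{\frac{d(r+1)}{4r^2}}=\frac{X^{1+O(\eps)}}q\Bigl(\frac{q^{\kappa_2(d)}}X\Bigr)^{1/r},
\]
which suffices.

Now suppose that $\theta<1/\kappa_1(d)$. Let $m$ attain the maximum defining $\kappa_1(d)$, and put $r=m(d+1)$. We apply \eqref{eq:voronoi}. With $U$ as in the proof of Lemma~\ref{lem:shift}, set
\[
H^*=\frac{fDq}{\Delta^2H},\qquad W^*(u)=\widehat W(\Delta^{-2}u)\,U(2u).
\]
We have $\widehat W(v)\ll(\Delta\|v\|)^{-j}$ for every $j$. We may therefore replace $\widehat W(H\xi/(fDq))$ in \eqref{eq:voronoi} by $W^*(\xi/H^*)$, with a total error $O(1)$. The pair $(h^*,W^*)$ is a weight of period $fD$, and $\|W^*\|_{d+1}\ll X^{O(\eps)}$.

If $H^*<1$, no terms remain. Otherwise $1\le H^*\le q^{1/2}$ for large $X$, because $\theta<2/d$. The constant subtracted from $\Kl_d$ in \eqref{eq:voronoi} then contributes $O(1)$ to the sum over $\xi$, and Theorem~\ref{thm:short}(a) applies to the rest. Since $(H^*)^d\ll q^dX^{-1+O(\eps)}$, we obtain in either case
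\[
S(\Phi_b)\ll1+\frac{X^{1+O(\eps)}}{q^{(d+1)/2}}\Bigl(\frac{q^d}X\Bigr)^{1-1/r}q^{\frac1{4r}\left(d+1+\frac dm\right)}
=1+\frac{X^{1+O(\eps)}}q\Bigl(\frac{q^{\kappa}}X\Bigr)^{1-1/r},
\]
where
\[
\kappa=d-\frac r{r-1}\cdot\frac{d-1}2+\frac{d+1+d/m}{4(r-1)}=\frac{d+1}2-\frac{d-3-d/m}{4(r-1)}=\kappa_1(d).
\]
As $q\le X^\theta$ and $\theta\kappa_1(d)<1$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BV}]
We insert Theorem~\ref{thm:short}(b) into Vaughan's proof of the Bombieri--Vinogradov theorem. Write $1_C=\sum_i b_i\operatorname{Ind}\psi_i$. By class field theory, $\psi_i$ is a Hecke character of a subfield $K_i\subset L$ of degree at most $d$. For unramified $p$ we have $\operatorname{Ind}\psi_i(\mathrm{Frob}_p)=\sum_{\N\mathfrak p=p}\psi_i(\mathfrak p)$. Frobenius reciprocity gives $\sum_{\psi_i=1}b_i=|C|/|G|$.

Let $f$ be a common multiple of the periods that Lemma~\ref{lem:ideals} attaches to the $\psi_i$. Factor each modulus as $q=q_0q_1$, where $q_1$ is the product of the primes $p\nmid f$ that divide $q$ exactly once. The sum of $q_0^{-2/3}$ over all possible $q_0$ converges. Each term in the theorem is $O(q^{-1}x\log x)$, so the moduli with $q_0>(\log x)^B$ contribute $O(x(\log x)^{2-B/3})$. We take $B$ large and discard them.

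Put $\Delta=x^{-\eps}$, and smooth the sum over $p\le y$ as in the preceding proof, discarding intervals below $\Delta x$. The total error is $O(\Delta x(\log x)^3)$. For $\Delta x\le X\le x$ and a primitive character $\chi$, define
\[
\Psi_i(X,\chi)=\sum_{\mathfrak n}\Lambda(\mathfrak n)\psi_i(\mathfrak n)\chi(\N\mathfrak n)V_\Delta(\N\mathfrak n/X)-1_{\psi_i=1,\,\chi=1}\,X\!\int V_\Delta,
\]
where $\mathfrak n$ runs over the ideals of $K_i$. Detect the congruence with characters, and replace each character by the primitive one inducing it. Ideals whose norm is not prime, ramified primes, and primes dividing $q$ cost $O(x^{1/2}(\log x)^3)$ for each modulus. This is acceptable because $\theta<1/2$. Since $\sum_{q\le x,\,k\mid q}1/\varphi(q)\ll(\log x)/\varphi(k)$, it suffices to show for each $i$ that
\begin{equation}\label{eq:BVgoal}
\sum_{k}\frac1{\varphi(k)}\ \sideset{}{^*}\sum_{\chi\ (\mathrm{mod}\ k)}\ \max_{\Delta x\le X\le x}|\Psi_i(X,\chi)|\ll\frac x{(\log x)^{A+2}}.
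\end{equation}
Here the star restricts to primitive characters. The integer $k=k_0k_1\le x^\theta$ is factored as above, and satisfies $k_0\le(\log x)^B$ and $L\cap\Q(\zeta_k)=\Q$.

The last condition ensures that $\psi_i\cdot(\chi\circ\N)$ is trivial only when both $\psi_i$ and $\chi$ are. For $k\le(\log x)^B$, the Siegel--Walfisz theorem for Hecke characters \cite{Goldstein} and partial summation give $\Psi_i(X,\chi)\ll_{A',B}x(\log x)^{-A'}$ for every $A'$. We may therefore assume that $k>(\log x)^B$, and hence that $k_1>1$.

Let $R=x^\eps$, and use subscripts to restrict a function to ideals of norm at most $R$ or greater than $R$. On ideals of norm greater than $R$, Vaughan's identity reads
\[
\Lambda=\mu_{\le R}*\log\N-\mu_{\le R}*\Lambda_{\le R}*1+\mu_{>R}*(\Lambda_{>R}*1).
\]
The first two terms produce $x^{O(\eps)}$ sums of the form $\sum_{\mathfrak n}\psi_i(\mathfrak n)\chi(\N\mathfrak n)V(\N\mathfrak n/X')$, with coefficients $O(\log x)$. Here $1\le X'\le x$, and $V(u)$ is $V_\Delta(u)$ or $V_\Delta(u)\log u$. Apply Lemma~\ref{lem:ideals}, and absorb the component of $\chi$ modulo $k_0$ into a weight of period $fk_0$. Let $r$ attain the minimum defining $\kappa_2(d)$. Since $[K_i:\Q]\le d$, Theorem~\ref{thm:short}(b) with modulus $k_1$ bounds each sum by
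\[
x^{1+O(\eps)}k^{-1}\bigl(k^{\kappa_2(d)}/x\bigr)^{1/r}.
\]
Their contribution to \eqref{eq:BVgoal} is $O(x^{1-(1-\theta\kappa_2(d))/r+O(\eps)})$, which is acceptable.

In the third term, group the ideals by norm. This gives a sum $\sum_{u,v>R}\alpha_u\beta_v\chi(uv)V_\Delta(uv/X)$. Its coefficients are independent of $\chi$ and $X$, and satisfy $|\alpha_u|\le\tau_d(u)$ and $|\beta_v|\le\tau_d(v)\log v$, where $\tau_d$ is the $d$-fold divisor function. Divide into dyadic ranges $u\asymp M_1$, $v\asymp M_2$, and $k\asymp Q$, with $M_1M_2\ll x$. Separate $u$, $v$, and $X$ by Mellin inversion on the imaginary axis, where the Mellin transform of $V_\Delta$ has $L^1$-norm $O(\log x)$. By Cauchy's inequality and the large sieve \cite[Theorem 7.13]{IK}, each range contributes
\[
\ll\frac{(\log x)^{O_d(1)}}Q\bigl(M_1M_2(M_1+Q^2)(M_2+Q^2)\bigr)^{1/2}
\ll(\log x)^{O_d(1)}\Bigl(\frac xQ+\frac x{R^{1/2}}+Qx^{1/2}\Bigr).
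\]
Since $(\log x)^B\ll Q\ll x^\theta$, this proves \eqref{eq:BVgoal} once $B$ is large enough.
\end{proof}

\end{document}
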